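\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algpseudocode}

\newcommand{\rev}[1]{\overleftarrow{#1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\mycap}[1]{\smallskip\noindent\textbf{\textit{#1}}}
\algtext*{EndWhile}
\algtext*{EndLoop}
\algtext*{EndIf}

\title{Nearly Tight Bounds for\\ Online Lempel-Ziv Parsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a factor $(\log\log n)^{O(1)}$, the time needed to compute the Lempel-Ziv decomposition online when the input is packed in machine words. For a string of length $n$ over an alphabet of size $\sigma$, this time is $\min\{n,\, n\log\sigma/\sqrt{\log n}\}$. The lower bound is unconditional. It holds for uniformly random strings, for randomized algorithms with unlimited memory, and even if every factor may be reported $n^{0.99}$ letters late. The upper bound is attained by a new online algorithm, which takes $o(n)$ time on small alphabets.
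\end{abstract}

\section{Introduction}

A compressor working on a stream has to produce the factors of the Lempel-Ziv decomposition~\cite{LZ} while the input is still arriving. A string of length $n$ over an alphabet of size $\sigma$ arrives in only $O(n/\log_\sigma n)$ machine words,\footnote{All logarithms without a subscript are binary.} so one may hope to spend constant time per word. We show that this is impossible, and we find out how much time per word is really needed.

Much of the work on Lempel-Ziv parsing aimed at linear time in small space. This was done both online~\cite{OS,Star,Yam} and offline; an example of the latter is the algorithm of Kosolobov~\cite{Kos}, which needs only $\epsilon n$ bits besides the input. When space is not an issue, Ukkonen's suffix tree with hashing gives an online algorithm with $O(n)$ expected time~\cite{Gus,Ukk} (see~\cite{KopKuc} for worst-case bounds per letter). Kempa and Kociumaka~\cite{KK24} were the first to go below $n$ on all strings over a small alphabet. Their algorithm takes $O(n\log\sigma/\sqrt{\log n})$ time, that is, $O(\sqrt{\log n})$ per word, but it needs the whole string in advance.

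Less is known about lower bounds. On general ordered alphabets $\Omega(n\log\sigma)$ comparisons are necessary~\cite{KosLB}. In the word RAM, an improvement of~\cite{KK24} would give a faster algorithm for dictionary matching~\cite{KK25}, but this is only a conditional barrier. Unconditional bounds are known for some other online string problems~\cite{CJS}. For online Lempel-Ziv parsing in the word RAM, we know of no lower bound above the cost of reading the input, and of no algorithm taking $o(n)$ time on all binary strings.

This paper provides both, and the two bounds nearly meet. An algorithm has \emph{delay} $\Delta$ if it reports each factor before it has read $\Delta$ further letters (a precise definition is given below). Denote $\lambda = \log\log n$.

\begin{theorem}\label{ThLower}
Let $2\le\sigma\le 2^{\sqrt{\log n}}$ and $\Delta\le n/2^{\lambda\sqrt{\log n}}$. Suppose that a randomized algorithm with delay $\Delta$ correctly reports the lengths of the Lempel-Ziv factors of a uniformly random string with probability at least $2/3$. Then its expected number of memory accesses is
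$$\Omega\left(\frac{n\log\sigma}{\lambda^{3/2}\sqrt{\log n}}\right).$$
If $\Delta = O(\log_\sigma n)$, then $\lambda^{3/2}$ can be replaced with $\lambda$.
\end{theorem}

\begin{theorem}\label{ThUpper}
There is a Las Vegas algorithm with delay $O(\log_\sigma n)$ that computes the Lempel-Ziv decomposition of any string in $O(\lambda^2 n\log\sigma/\sqrt{\log n})$ expected time.
\end{theorem}

For $\sigma > 2^{\sqrt{\log n}}$, the proof of Theorem~\ref{ThLower} applies to strings over the first $2^{\lfloor\sqrt{\log n}\rfloor}$ letters and gives $\Omega(n/\lambda^{3/2})$, so on such alphabets packing is almost useless. Thus, for all alphabets and all delays from $\Theta(\log_\sigma n)$ to $n/2^{\lambda\sqrt{\log n}}$, the complexity of the problem is $\min\{n, n\log\sigma/\sqrt{\log n}\}$ up to a factor $\lambda^{O(1)}$. The table compares our bounds with earlier ones.

\begin{center}\small
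\begin{tabular}{|c|l|l|}
\hline
Time & Note & Author(s)\\
\hline
$O(n(\log\sigma+\lambda))$ & offline, $\epsilon n$ extra bits & Kosolobov~\cite{Kos}\\
$O(n\log\sigma/\sqrt{\log n})$ & offline, $O(n\log\sigma)$ bits & Kempa, Kociumaka~\cite{KK24}\\
$O(n\log^3 n)$ & online, $O(n\log\sigma)$ bits & Okanohara, Sadakane~\cite{OS}\\
$O(n\log^2 n)$ & online, $O(n\log\sigma)$ bits & Starikovskaya~\cite{Star}\\
$O(n\log n)$ & online, $O(n\log\sigma)$ bits & Yamamoto et al.~\cite{Yam}\\
$O(n)$ & online, expected & Ukkonen~\cite{Ukk}, see~\cite{Gus}\\
$O(\lambda^2 n\log\sigma/\sqrt{\log n})$ & online, expected & this paper\\
$\Omega(\lambda^{-1}n\log\sigma/\sqrt{\log n})$ & online, $\sigma\le 2^{\sqrt{\log n}}$ & this paper\\
\hline
\end{tabular}
\end{center}

Two questions remain open. Theorem~\ref{ThLower} says nothing about algorithms that read the whole string first. Also, our algorithm is not lightweight: we bound the number of words it uses only by its running time.

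The square root arises as follows. Let $\sigma=2$ and suppose that an algorithm makes $t$ memory accesses per word. Each word brings about $\log n$ new substrings of length about $\log n$. So one written cell has to serve a stretch of $(\log n)/t$ overlapping substrings, and its address can reflect only their common part. This common part is too short to be selective in any portion of the input longer than $n/2^{(\log n)/t}$. To be sure that a factor cannot be extended, the algorithm must therefore look separately at roughly $(\log n)/t$ portions of geometrically growing age. Hence $t^2$ is at least about $\log n$.

Our proof makes this precise within the chronogram method~\cite{FS}. Its closest relatives are the lower bounds for buffered dictionaries by Verbin and Zhang~\cite{VZ} and by Iacono and P\u{a}tra\c{s}cu~\cite{IP}. There the inserted keys are independent, whereas each of our keys adds just one letter to the previous key. We also use cell sampling~\cite{Lar,PTW} and the idea of replacing a set of written cells with a Bloom filter~\cite{PT}.

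Our algorithm, like those of~\cite{Star,Yam}, indexes a string of meta-letters, and like those of~\cite{Kos,Yam}, it searches for factors by two-dimensional queries. We obtain the meta-letters from synchronizing sets~\cite{KK19}. This leaves few points and queries, all in very small grids, and we design a fast incremental structure for such grids.

\subsubsection{Preliminaries.}
For integers $i,j$, we write $[i..j]=\{i,\ldots,j\}$ and $[i..j)=[i..j{-}1]$. Letters of a string $u$ are numbered from zero, $u[i..j)$ is $u[i]\cdots u[j{-}1]$, and $\rev{u}$ is $u$ reversed. A \emph{$k$-gram} is a string of length $k$. The input is a string $s$ of length $n$ over $[0..\sigma)$, where $\sigma\le n$ is a power of two. We assume that $n$ is known and sufficiently large. An \emph{earlier occurrence} of $s[p..q)$ is an occurrence starting before $p$. The \emph{Lempel-Ziv decomposition} splits $s$ from left to right into \emph{factors}. Each factor is the longest prefix of the remaining suffix that has an earlier occurrence, or one letter if this prefix is empty. There are $O(n/\log_\sigma n)$ factors~\cite{LZ}. A factor is reported as a letter or as a length together with an earlier occurrence.

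We use the word RAM with $O(1)$ registers and with cells and addresses of $w=\Theta(\log n)$ bits. The algorithm requests $s$ from left to right in words of $r=\Theta(\log_\sigma n)$ letters. Each received word is written to memory, which counts as one memory access, and can be reread later. The algorithm has \emph{delay} $\Delta$ if every factor $s[p..q)$ with $q<n$ is reported after $s[q]$ is received and before $s[q{+}\Delta]$ is received. The online model of~\cite{Star} corresponds to $\Delta=O(r)$. All our dictionaries are hash tables with $O(1)$ expected amortized time per operation, and all our shared lookup tables are built in $O(\sqrt n)$ time.

Theorem~\ref{ThLower} is proved in Section~\ref{SectLower}. Section~\ref{SectGrid} describes the structure for small grids, and Section~\ref{SectUpper} uses it to prove Theorem~\ref{ThUpper}. Apart from the parameter $G$ shared by the last two sections, the notation introduced in each section is local to it.

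\section{Lower Bound}\label{SectLower}

Let $\sigma$ and $\Delta$ be as in Theorem~\ref{ThLower}, and put $\epsilon=2^{-10}$. Let $k$ be the least integer with $\sigma^{k-1}\ge n/\epsilon$. Then $k=\Theta(\log_\sigma n)$, $k\ge\sqrt{\log n}$, and $\sigma^k<\sigma^2n/\epsilon$. Let $D$ be the least multiple of $r$ that is at least $\max\{2\Delta,200k\}$; the only fact about $r$ that we use is $r=O(k)$. We cut $s$ into $m=\lfloor n/D\rfloor$ \emph{blocks} of length $D$ and a remainder. Denote $J=\lfloor D/(10k)\rfloor$. Note that $J\ge20$ and $Jm=\Theta(n/k)$.

\subsection{Main Tools}

We need two facts about random strings. Lemma~\ref{Trials} says that the parsing of a random block certifies the absence of many $k$-grams, and that these cannot be confined to a small set. Lemma~\ref{Avoid} says that a long random string is very unlikely to avoid a large set of $k$-grams.

Put $k_0=k-30$. A string is \emph{saturated} if at most $\sigma^{k_0-1}/32$ of all $k_0$-grams are absent from it.

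\begin{lemma}\label{Saturated}
A random string of length at least $n/3$ is saturated with probability at least $0.99$.
\end{lemma}
\begin{proof}
The number of occurrences of a fixed $k_0$-gram has mean at least $n\sigma^{-k_0}/4$. Two given positions at distance $d<k_0$ are both occurrences with probability at most $\sigma^{-k_0-d}$, so the variance is at most three times the mean. By Chebyshev's inequality, the $k_0$-gram is absent with probability at most $12\sigma^{k_0}/n$. By Markov's inequality, the string is not saturated with probability at most $384\sigma^{k_0+1}/n\le384/2^{17}$.\qed
\end{proof}

Consider a block $Y=s[b..b{+}D)$ and a set $B\subseteq[b..b{+}D/2)$. We call $B$ \emph{correct} if it is the set of all starting positions of factors in this range. We call $B$ \emph{dense} if it meets every $3k$ consecutive positions of the range. Put $p_1=\min B$ and $p_{j+1}=\min\{p\in B\colon p\ge p_j+2k\}$. If $B$ is dense, then $p_1,\ldots,p_J$ exist and $p_J+2k\le b+5kJ\le b+D/2$.

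For $j\in[1..J]$, let $p'<p''$ be the two elements of $B$ following $p_j$. If they exist, $p'<p_j+k$, and $p''<p'+k$, we say that the \emph{$j$th trial yields} the $k$-gram $s[p'..p'{+}k)$. The yielded $k$-grams are determined by $Y$ and $B$. If $B$ is correct, each of them properly extends a factor and so has no earlier occurrence. In this case they are pairwise distinct and absent from $s[0..b)$.

\begin{lemma}\label{Trials}
Fix a saturated prefix $s[0..b)$ and a set $Z$ of at most $\epsilon\sigma^k$ $k$-grams. Let $Y$ be random and $B$ correct. The probability that $B$ is dense and fewer than $J/2$ trials yield $k$-grams outside $Z$ is at most $2^{-J/2}$.
\end{lemma}
\begin{proof}
Say that trial $j$ \emph{fails} if $p_j$ exists, $p_j+2k\le b+D/2$, and the trial does not yield a $k$-gram outside $Z$. Whether a factor starts at $p$ is determined by $s[0..p]$. Hence, given $p_j$ and $s[0..p_j]$, the subsequent letters are uniform and independent, and the outcomes of the previous trials are fixed. Under this conditioning, trial $j$ can fail only in one of three ways.
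\begin{enumerate}
\item The factor at $p_j$ is shorter than $k_0$. Then $s[p_j..p_j{+}k_0)$ is absent from $s[0..b)$. By saturation, this has probability at most $1/32$.
\item The factor at $p_j$ has length at least $k$. This has probability at most $n\sigma^{1-k}\le\epsilon$.
\item For some $p\in[p_j{+}k_0..p_j{+}k)$, the string $s[p..p{+}k)$ has an earlier occurrence or belongs to $Z$. This has probability at most $30(n\sigma^{-k}+\epsilon)\le45\epsilon$.
\end{enumerate}
The sum is less than $1/8$. So at least $J/2$ trials fail with probability at most $2^J8^{-J/2}=2^{-J/2}$.\qed
\end{proof}

Let $X$ be a string of length $M\ge2k$, let $\ell\in[1..k)$, and put $K=\lceil M/(2\ell)\rceil$. For $j\in[0..K)$, denote $x_j=X[j\ell..j\ell{+}k)$, and let $u_j$ be the prefix of $x_j$ of length $k-\ell$. For a $(k{-}\ell)$-gram $u$, let $N_u=|\{j\colon u_j=u\}|$. We call $X$ \emph{typical} if
\begin{itemize}
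\item[(a)] $\sum_u|N_u-K\sigma^{\ell-k}|\le\epsilon K/2$, and
\item[(b)] at most $\epsilon K/16$ indices $j$ satisfy $x_j\in\{x_0,\ldots,x_{j-1}\}$.
\end{itemize}
The point of the next lemma is that its exponent is proportional to $M/\ell$, although $X$ has only $M/k$ non-overlapping $k$-grams.

\begin{lemma}\label{Avoid}
Let $k^2\sigma^{k-\ell}\le K\le n/w$ and let $X$ be random. Then $X$ is typical with probability $1-o(1)$. For every set $Z$ of more than $\epsilon\sigma^k$ $k$-grams, the probability that $X$ is typical and contains at most $\epsilon K/16$ distinct elements of $Z$ is at most $2^{-\epsilon K/8}$.
\end{lemma}
\begin{proof}
Each $N_u$ is a sum of $K$ indicators with mean $\sigma^{\ell-k}$, and each indicator is correlated with at most $2k$ of them. So the variance of $N_u$ is at most $2kK\sigma^{\ell-k}$, and the sum in (a) has expectation at most $\sqrt{2kK\sigma^{k-\ell}}\le K\sqrt{2/k}$. For $i\ne j$ we have $\Pr[x_i=x_j]=\sigma^{-k}$, even if the two substrings overlap. So the number in (b) has expectation at most $K^2\sigma^{-k}\le K/w$. Markov's inequality gives the first claim.

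Let $\delta(u)$ be the fraction of the $k$-grams with prefix $u$ that lie in $Z$, and let $\chi_j$ be the indicator of $x_j\in Z$. Condition on the letters of $X$ up to the end of $u_j$. They determine $x_0,\ldots,x_{j-1}$, and the conditional expectation of $2^{-\chi_j}$ is $1-\delta(u_j)/2\le e^{-\delta(u_j)/2}$. Therefore $\Phi=\prod_j e^{\delta(u_j)/2}2^{-\chi_j}$ satisfies $\E\Phi\le1$. On the event in question, (a) gives $\sum_j\delta(u_j)=\sum_uN_u\delta(u)\ge\epsilon K/2$, and (b) gives $\sum_j\chi_j\le\epsilon K/8$. Thus $\Phi\ge2^{\epsilon K/8}$ on this event, and we apply Markov's inequality again.\qed
\end{proof}

\subsection{Rounds and Epochs}

Consider an algorithm as in Theorem~\ref{ThLower} that makes $T$ memory accesses, or \emph{probes}, in expectation. Fix its coins so that twice the error probability plus the expected number of probes divided by $3T$ is at most $1$. We obtain a deterministic algorithm with error probability at most $1/2$ and at most $3T$ expected probes.

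For $j\in[0..m)$, \emph{round} $j$ lasts from the request for the first word of block $j$ to the request for the first word after this block (or to the end of the work). We keep the total length of the reported factors in a register, so the algorithm in effect reports starting positions. We also save all registers to memory at the end of each round and load them at the start of the next. The expected number of probes becomes $T'\le3T+O(m)$.

A round \emph{reports} the set $B$ of those positions in the first half of its block that are output during this round. The round is \emph{wrong} if $B$ is not correct. Since $D\ge2\Delta$, a successful execution has no wrong rounds.

Put $t=\max\{1,200T'/(Jm)\}$. Since $Jm=\Theta(n/\log_\sigma n)$, it suffices to prove that $t=\Omega(\sqrt{\log n}/\lambda^{3/2})$, and that $t=\Omega(\sqrt{\log n}/\lambda)$ when $J=O(1)$. Let $c\le1/4$ be a small positive constant, to be fixed in Lemma~\ref{Epoch}. We may assume that $t\le c^2\sqrt{\log n}/\lambda$. Define
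$$\ell=\left\lfloor\frac{ck}{t\lambda}\right\rfloor\ge4,\qquad a=\left\lfloor\frac{J}{10\log w}\right\rfloor.$$
An integer $i$ is \emph{admissible} if
\begin{equation}\label{Adm}
\max\{\sigma^2w^2,\;w^4\sigma^{2-\ell}m\}\le w^i\le m/w.
\end{equation}

Fix an admissible $i$ and a round $j\ge\lfloor m/2\rfloor$. Write the input preceding this round as $PX$, where $X$ consists of the last $w^i$ blocks. We use the notation of Lemma~\ref{Avoid} with $M=Dw^i$. Since $\sigma^k=O(\sigma^2mD)$ and $k=O(w)$, the hypothesis of that lemma follows from~(\ref{Adm}).

Let $R$ be the set of cells written during the $w^{i-1}$ rounds preceding round~$j$. Let $W$ be the set of cells outside $R$ written during the $w^i$ rounds preceding round~$j$. We call $W$ the cells of \emph{epoch} $i$. Different epochs have disjoint sets of cells. Denote $V=tJw^i$.

A block $Y$ is \emph{light} if, on the input $PXY$, round $j$ probes at most $tJ$ distinct cells, at most $a$ of which are in $W$, and reports a dense set. For a fixed $P$, we call $X$ \emph{regular} if
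\begin{enumerate}
\item $X$ is typical and $PX$ is saturated;
\item $|W|\le V$ and $|R|\le V/w$;
\item round $j$ is wrong for at most a $100/m$ fraction of the blocks $Y$.
\end{enumerate}
A regular $X$ is \emph{easy} if at least a quarter of all blocks $Y$ are light.

\begin{lemma}\label{Epoch}
If $c$ is small enough, then for every admissible $i$, every $j\ge\lfloor m/2\rfloor$, and every $P$, the fraction of easy strings $X$ is at most $2^{-\epsilon K/16}$.
\end{lemma}
\begin{proof}
We show that a short description of the memory left by an easy string identifies a large set of $k$-grams which this string almost avoids.

\mycap{Sketches.} A \emph{sketch} consists of a set $F$ of addresses and two lists $H_R,H_S$ of pairs (address, content). Given a sketch and a block $Y$, we simulate round $j$ as follows. When a cell is probed for the first time, we take its content from the lists if it is listed. If it is unlisted and belongs to $F$, we abort. Otherwise we use the content it had after $P$ was processed.

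We call $Y$ \emph{resolved} if the simulation completes the round, probes at most $tJ$ cells, at most $a$ of which are in $H_S$, and reports a dense set. Put $\varphi=1/(20t)$. The \emph{weight} of a resolved block is $w^{\alpha}(1-\varphi)^{-\beta}$, where $\alpha$ is the number of probed cells from $H_S$ and $\beta$ is the number of probed unlisted cells. Other blocks have weight zero. Since $1-\varphi\ge4^{-\varphi}$, every weight is at most $w^a4^{\varphi tJ}\le2^{J/5}$. Let $A$ be the average weight over all $\sigma^D$ blocks. None of these notions depends on $X$.

A sketch \emph{fits} $X$ if $F\supseteq W$, and $H_R$ and $H_S$ list the cells of $R$ and of some $S\subseteq W$, respectively, with their contents at the start of round $j$. In this case the simulation agrees with the real execution until it aborts. Let $A'$ be the contribution to $A$ of those blocks on which the real round is wrong. A fitting sketch is \emph{good} for $X$ if $|S|\le2V/w$ and
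\begin{equation}\label{Good}
A-\frac{m}{800}A'\ge\frac1{16}.
\end{equation}

\mycap{One sketch is good for many easy strings.} Fix an easy $X$. Put each address in $F$ independently with probability $\varphi$, and each cell of $W$ in $S$ independently with probability $1/w$. Condition on the event $F\supseteq W$, whose probability is at least $\varphi^V$, and consider the resulting fitting sketch.

Only light blocks can be resolved. Suppose that the real round on a light block probes $\alpha$ cells of $W$ and $\beta$ cells outside $W\cup R$. This block is resolved with probability exactly $w^{-\alpha}(1-\varphi)^{\beta}$, so its expected weight is $1$. Hence $\E A\ge1/4$ and $\E A'\le100/m$. The left side of~(\ref{Good}) thus has expectation at least $1/8$ and never exceeds $2^{J/5}$. So (\ref{Good}) holds with probability at least $2^{-J/5-4}$. By the Chernoff bound, $\Pr[|S|>2V/w]\le e^{-V/(3w)}\le e^{-Jw/3}\le2^{-J/5-5}$.

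Consequently, with probability at least $\varphi^V2^{-J/5-5}=2^{-O(V\lambda)}$, the set $F$ can be extended to a sketch good for $X$. The distribution of $F$ does not depend on $X$, so a single $F$ has this property for a $2^{-O(V\lambda)}$ fraction of all easy strings. The two lists contain at most $3V/w$ pairs of words, so there are $2^{O(V)}$ choices for them. Hence a single sketch is good for a set $\mathcal X$ containing a $2^{-O(V\lambda)}$ fraction of all easy strings. The hidden constant does not depend on $c$, and
$$V\lambda\le\frac{tM\lambda}{10k}\le\frac{cM}{10\ell}\le\frac{cK}5.$$
We fix $c$ so that this fraction is at least $2^{-\epsilon K/16}$. It remains to prove that $\mathcal X$ contains at most a $2^{-\epsilon K/8}$ fraction of all strings $X$. We may assume $\mathcal X\ne\emptyset$.

\mycap{The set $Z$.} For our sketch, let $\nu$ be the probability distribution on blocks proportional to their weights. By~(\ref{Good}), $\nu(Y)\le2^{J/5+4}\sigma^{-D}$ for every $Y$. Also by~(\ref{Good}), for every $X\in\mathcal X$ the round is wrong with $\nu$-probability $A'/A\le800/m$. For a resolved $Y$, let $Q(Y)$ be the set of $k$-grams yielded by the trials for the set reported in the simulation. Put $\theta=J\sigma^{-k}/8$ and
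$$Z=\{q\colon\Pr\nolimits_\nu[q\in Q(Y)]\ge\theta\}.$$
This set is the same for all $X\in\mathcal X$.

First, $Z$ is large. We have $\E_\nu|Q(Y)\setminus Z|\le\sigma^k\theta=J/8$. So $|Q(Y)\setminus Z|<J/2$ with $\nu$-probability at least $3/4$. Take any $X\in\mathcal X$. With $\nu$-probability at least $1/2$, this inequality holds and the round is not wrong. For such $Y$, the correct set is dense and the yielded $k$-grams are distinct, so fewer than $J/2$ trials yield $k$-grams outside $Z$. These $Y$ form at least a $2^{-J/5-5}$ fraction of all blocks. This exceeds $2^{-J/2}$ because $J\ge20$. By Lemma~\ref{Trials}, $|Z|>\epsilon\sigma^k$.

Second, every $X\in\mathcal X$ almost avoids $Z$. If an element of $Q(Y)$ occurs in $X$, the round is wrong. Since $|Q(Y)|\le J$, the sum of $\Pr_\nu[q\in Q(Y)]$ over the distinct $k$-grams $q$ of $X$ is at most $800J/m$. So the number of these $k$-grams lying in $Z$ is at most $800J/(m\theta)=O(\sigma^2D)$. This is less than $\epsilon K/16$, because $K\ge D\sigma^2w^2/(2k)$ by~(\ref{Adm}).

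All strings of $\mathcal X$ are typical, so Lemma~\ref{Avoid} gives the required bound.\qed
\end{proof}

\subsection{Proof of Theorem~\ref{ThLower}}

Let $s$ be random and choose $j$ uniformly from $[\lfloor m/2\rfloor..m)$. For every fixed $d\in[0..\lfloor m/2\rfloor]$, round $j-d$ makes at most $2T'/m\le tJ/100$ probes in expectation. Fix an admissible $i$.

We first bound the probability that $X$ is regular. By Lemmas~\ref{Saturated} and~\ref{Avoid}, condition~1 fails with probability at most $0.01+o(1)$. By Markov's inequality, condition~2 fails with probability at most $0.02$. For condition~3, note that with probability at least $1/2$ no round before $j$ is wrong, while $j$ is the first wrong round with probability at most $\frac12\cdot\frac2m=\frac1m$. Hence the probability that no earlier round is wrong and condition~3 fails is at most $0.01$, and condition~3 holds with probability at least $0.49$. Altogether, $X$ is regular with probability at least $0.46-o(1)$.

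By Lemma~\ref{Epoch}, $X$ is easy with probability $o(1)$. So, with probability at least $\frac34\cdot0.46-o(1)$, the string $X$ is regular and the block of round $j$ is not light. Now we exclude three events.
\begin{itemize}
\item The round makes more than $tJ$ probes. This has probability at most $0.01$.
\item $X$ is regular and the round is wrong. This has probability at most $100/m$.
\item The correct set is not dense. Then some $3k$-gram occurs twice in $s$, which has probability at most $n^2\sigma^{-3k}=o(1)$.
\end{itemize}
In the remaining case the round probes at least $a+1$ cells of epoch $i$. This happens with probability at least $1/4$. Epochs are disjoint, so if $I$ is the number of admissible $i$, then
\begin{equation}\label{Sum}
tJ/100\ge I(a+1)/4.
\end{equation}

It remains to estimate $I$. We have $(\ell-2)\log\sigma=\Omega(\log n/(t\lambda))$, and this is $\Omega(\sqrt{\log n})$ by our assumption on $t$. The assumptions on $\Delta$ and $\sigma$ give $\log m-2\log\sigma\ge\frac12\lambda\sqrt{\log n}$. By~(\ref{Adm}),
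$$I\ge\frac{\min\{(\ell-2)\log\sigma,\ \log m-2\log\sigma\}}{\log w}-O(1)=\Omega\left(\min\left\{\frac{\log n}{t\lambda^2},\sqrt{\log n}\right\}\right).$$
Since $a+1\ge J/(10\log w)$, inequality~(\ref{Sum}) gives $t=\Omega(I/\lambda)$, and therefore $t=\Omega(\sqrt{\log n}/\lambda^{3/2})$. If $J=O(1)$, it gives $t=\Omega(I)$, and therefore $t=\Omega(\sqrt{\log n}/\lambda)$. This proves Theorem~\ref{ThLower}.

\section{Small Grids}\label{SectGrid}

Fix a power of two $G=\Theta(\sqrt{\log n}/\lambda)$. A \emph{point} is a pair $(x,y)$ of binary strings of length $G$; it carries a one-word label. This section proves the following lemma.

\begin{lemma}\label{Grid}
A set of points can be created in $O(1)$ time and maintained under the following operations:\\
1. insertion of a point (ignored if the point is present) in $O(\lambda)$ expected amortized time;\\
2. given $u$ and $v$, finding a point $(x,y)$ such that $u$ is a prefix of $x$ and $v$ is a prefix of $y$, if there is one, in $O(G\lambda^2)$ expected time.
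\end{lemma}

We apply the logarithmic method~\cite{BS} to wavelet matrices~\cite{CNO}. A matrix is obtained by merging two smaller ones, because building it from scratch is too slow. To recover points quickly we use shortcuts in the spirit of ball inheritance~\cite{CLP}. Rebuilding all shortcuts after each merge is also too slow, so we build long shortcuts rarely and let the search return to older matrices to use them.

\subsection{Main Tools}

Fix a power of two $\beta=\Theta(\log n)$. Consider packed sequences of $m\ge\beta$ fields in total, with $f=O(G)$ bits per field. A table lookup processes $\Theta((\log n)/f)$ fields at once (see~\cite{BGKS,CP,MNV}). So each of the following takes $O(mf/\log n)$ time:
\begin{itemize}
\item stably partitioning a sequence, or merging two sequences, as dictated by a given bit array;
\item merging two sorted sequences and producing the bit array of this merge;
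\item extracting or setting one bit in all fields;
\item filling the fields with $0,1,2,\ldots$ modulo a power of two.
\end{itemize}
Likewise, in $O(m/\log n)$ time a bit array of length $m$ can be prepared for constant-time \emph{rank} queries, which count the ones in a prefix.

\begin{lemma}[see~\cite{Wil}]\label{Pred}
A set of $O(\log n)$-bit integers can be maintained under insertions and predecessor queries in $O(\lambda)$ expected amortized time per insertion and $O(\lambda)$ expected time per query.
\end{lemma}

\subsection{Data Structure}

\mycap{Groups.} A dictionary filters out repeated points. The others are numbered in order of arrival and stored in an array. A \emph{group of level $j$} consists of the points with numbers in $[i2^j\beta..(i{+}1)2^j\beta)$ for some $i$. We build a group when its last point arrives and never discard it. There are at most $4^G$ points, so $j<2G$. At any moment, the set consists of at most $2G$ disjoint groups and fewer than $\beta$ \emph{pending} points. The pending points are also kept in a packed sequence.

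For a group $E$ and $a\in[0..G]$, let $L(E,a)$ be the list of the points of $E$ sorted by the \emph{key} formed by $\rev{x[0..a)}$, then $y$, then the number of the point. For $a<G$, let $X(E,a)$ be the array of the bits $x[a]$ in the order of $L(E,a)$. Then $L(E,a{+}1)$ is the stable partition of $L(E,a)$ by $X(E,a)$. If $E$ has positive level and halves $E_0,E_1$, then $L(E,a)$ is a merge of $L(E_0,a)$ and $L(E_1,a)$. Let $T(E,a)$ be the bit array of this merge. We store all arrays $X$ and $T$ with rank support, and the packed sequence of the strings $y$ in the order of $L(E,0)$.

At level $0$ we sort the points in $O(\beta\lambda)$ time. We then compute all lists explicitly, in packed form, by $G$ partitions in $O(G^2)=O(\beta)$ time. At positive levels the lists are not stored. We obtain $T(E,0)$ by merging the sequences of $y$'s of the halves. Then, for $a=0,\ldots,G-1$, we obtain $X(E,a)$ by merging $X(E_0,a)$ and $X(E_1,a)$ as dictated by $T(E,a)$, and we obtain $T(E,a{+}1)$ by partitioning $T(E,a)$ as dictated by $X(E,a)$. This takes $O(|E|G/\log n)$ time, which is $O(G^2/\log n)=O(1)$ per point over all levels.

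\mycap{Shortcuts.} Let $E$ have level $j>0$ and let $\rho$ be a power of two dividing both $j$ and $a$. We equip $L(E,a)$ with two \emph{shortcuts of length $\rho$}. Given a position in $L(E,a)$, the \emph{level shortcut} returns the group $E'$ of level $j-\rho$ containing the same point and its position in $L(E',a)$. The \emph{bit shortcut}, present if $a<G$, returns its position in $L(E,a{+}\rho)$.

In both cases the points fall into $2^\rho$ \emph{classes}, given by $E'$ or by $x[a..a{+}\rho)$. Each class is contiguous in its target list and has the same order there as in $L(E,a)$. For each position of $L(E,a)$, we store the class of the point and its target position modulo $2^\rho\beta$. To compute these $O(\rho+\lambda)$-bit fields, we write the positions in the order of the target lists and carry them to $L(E,a)$ by $\rho$ rounds of merging, dictated by the arrays $T$ or $X$. Each round sets one bit of the class.

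Next, we cut $L(E,a)$ into chunks of $2^\rho\beta$ positions. The points of one class in one chunk have consecutive target positions. We find where this range starts by $\rho$ rank queries and store the result. There are $|E|/\beta$ such ranges. The start of the range and the stored residue determine the target position, so a shortcut is followed in $O(1)$ time.

One shortcut is built in $O(|E|\rho(\rho+\lambda)/\log n)$ time. For a fixed $\rho$, a point takes part in $O((G/\rho)^2)$ shortcuts. Summing over the $O(\lambda)$ values of $\rho$, the time per point is $\sum_\rho O(G^2(1+\lambda/\rho)/\log n)=O(G^2\lambda/\log n)=O(1)$.

\mycap{Access.} To find the point at a given position of $L(E,a)$, we process $\rho=1,2,4,\ldots,G$, keeping the invariant that $\rho$ divides the current $j$ and $a$. If $2\rho$ does not divide $j$, we follow the level shortcut. If now $j=0$, we read the point from an explicit list and stop. Otherwise, if $2\rho$ does not divide $a$, we follow the bit shortcut. Since $j<2G$, we reach level $0$ at the latest when $\rho=G$. For $\rho<G$, the required bit shortcut exists because $2\rho$ divides $G$. Thus an access takes $O(\lambda)$ time.

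\mycap{Queries.} When a group is built, we access every $\beta$th point of each of its lists and put the keys in the structure of Lemma~\ref{Pred}, one structure per list. This costs $O(G^2\lambda/\beta)=O(1)$ per point over all levels. Hence the amortized insertion time is $O(\lambda)$.

Given $u$ and $v$, we scan the pending points in $O(G)$ time by table lookups. In each of the at most $2G$ groups $E$ covering the other points, we look for a key with prefix $\rev{u}v$ in $L(E,|u|)$. One predecessor query confines the first key not less than $\rev{u}v0\cdots0$ to $O(\beta)$ positions. A binary search with $O(\lambda)$ accesses finds this key, and we check its prefix. The total time is $O(G\lambda^2)$, which proves Lemma~\ref{Grid}.

\section{Online Parsing}\label{SectUpper}

Let $g$ be the largest multiple of $3$ with $g(\log\sigma+1)\le G$. If $g=0$, then $\log\sigma=\Omega(G)$, and the $O(n)$-time algorithm~\cite{Gus,Ukk} already satisfies Theorem~\ref{ThUpper}. So we assume that $g\ge3$, and hence $g=\Theta(G/\log\sigma)$. Put $h=\lfloor\frac18\log_\sigma n\rfloor$ and note that $h\ge4g$. We shall make $O(n/g)$ insertions and $O(\lambda n/h)$ queries in the structures of Lemma~\ref{Grid}.

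\subsection{Main Tools}

A string is \emph{periodic} if it has a period at most $g/3$, and \emph{aperiodic} otherwise. We use two consequences of the theorem of Fine and Wilf~\cite{FW}. First, if two periodic substrings overlap in at least $2g/3$ letters, their union is periodic. Second, a periodic string has the same smallest period as any of its substrings of length at least $2g/3$.

The following rule is the randomized construction of a synchronizing set from~\cite{KK19}. An aperiodic $g$-gram is \emph{marginal} if it becomes periodic when its first or last letter is removed. Order all aperiodic $g$-grams so that the marginal ones come first and the others follow in random order. A position $i\in[0..n{-}2g]$ is a \emph{cut} if some aperiodic $g$-gram starts in $[i..i{+}g]$ and the smallest of them occurs at $i$ or at $i+g$. This depends only on $s[i..i{+}2g)$. We include a proof of the properties we need.

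\begin{lemma}[see~\cite{KK19}]\label{Cuts}
If $q-p\ge3g-1$ and $[p..q{-}2g]$ contains no cut, then $s[p..q)$ is periodic. Any fixed interval of $d$ positions contains $O(1+d/g)$ cuts in expectation.
\end{lemma}
\begin{proof}
Let $[i..i{+}g)\subseteq[p..q{-}2g]$. Suppose that an aperiodic $g$-gram starts in $[i..i{+}2g)$, and let the smallest one start at $j$. Then whichever of $j$ and $j-g$ lies in $[i..i{+}g)$ is a cut, a contradiction. So all $g$-grams of $s[p..q)$ are periodic, and hence so is their union.

Consider two occurrences of marginal $g$-grams whose $(g{-}1)$-letter prefixes are periodic. They start at least $g/3$ apart, since otherwise the union of these prefixes would be periodic and would contain the first $g$-gram. The same holds for suffixes. So there are $O(1+d/g)$ cuts $i$ in the interval for which a marginal $g$-gram starts in $[i..i{+}g]$. For any other position $i$, the $g$-grams starting in $[i..i{+}g]$ are either all periodic or all aperiodic. In the first case $i$ is not a cut. In the second case the first $g/3$ of them are distinct, so $i$ is a cut with probability at most $6/g$.\qed
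\end{proof}

\begin{lemma}[see~\cite{Ukk}]\label{Ukkonen}
The suffix tree of a growing string $\mu$, whose letters occupy $O(1)$ words, can be maintained in $O(|\mu|)$ expected total time. When a letter $c$ is appended, the algorithm visits the locations in the tree of the suffixes of $\mu$ in order of decreasing length. It starts from the longest suffix with an earlier occurrence, and ends at the longest suffix $u$ such that $uc$ occurs in $\mu$, or at the empty suffix if there is no such $u$.
\end{lemma}

We store in each vertex the leftmost occurrence of its string. A vertex splitting an edge copies this value from the lower end of the edge, and the values never change. So the location of a substring gives its leftmost occurrence in $O(1)$ time.

\subsection{Indexing Data Structure}

\mycap{Spans.} An interval $[a..b)\subseteq[0..n)$ is a \emph{span} if its length is a multiple of $g$ not less than $2g$, the interval $[a..b{-}2g]$ contains exactly one cut, and this cut is $a$ or $b-2g$. Whether $[a..b)$ is a span depends only on the string $s[a..b)$.

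For consecutive cuts $c<c'$, we list first the spans $[c..c{+}2g{+}ig)$ with $0\le ig<c'-c$ by increasing $i$, and then the spans $[c'{-}ig..c'{+}2g)$ with $0<ig<c'-c$ by decreasing $i$. Before the first cut there are only spans of the second kind, and from the last cut on only spans of the first kind. This lists all spans as $[a_0..b_0),[a_1..b_1),\ldots$ From one span to the next, each endpoint increases by at least $0$ and at most $g$. Also, $a_0<g$, and span $j+1$ exists whenever $b_j+g\le n$.

By Lemma~\ref{Cuts}, a fixed interval of length $d$ contains $O(1+d/g)$ spans in expectation. Using a table on $3g$-grams to find the cuts, we generate the spans in this order, as their letters arrive, in $O(n/g)$ expected total time.

\mycap{Meta-string.} The \emph{name} $N_j$ of span $j$ consists of its length, its first $2g$ letters, and its last letter. If the length is at least $3g$, then $s[a_j{+}1..b_j{-}1)$ is periodic by Lemma~\ref{Cuts}. Hence the name always determines $s[a_j..b_j)$. The \emph{step} $S_j$ is the pair $(s[a_{j-1}..a_j),\,s[b_{j-1}..b_j))$. Treating names and steps as letters of two disjoint alphabets, we form the string
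$$\mu=N_0S_1N_1S_2N_2\cdots$$
and maintain its suffix tree. For $i\le j$, the substring $\mu_{i,j}=N_iS_{i+1}\cdots S_jN_j$ is called a \emph{core}. It determines $s[a_i..b_j)$. The \emph{identifier} of a core consists of its length and its leftmost occurrence in $\mu$.

\mycap{Points.} A pair $(i,j)$ is \emph{critical} if $\mu_{i,j}$ has an earlier occurrence in $\mu$ but $S_i\mu_{i,j}S_{j+1}$ has none. These are exactly the cores visited in Lemma~\ref{Ukkonen} when $S_{j+1}$ is appended. So there are $O(|\mu|)$ critical pairs, and we obtain them with their identifiers at no extra cost.

We encode a string of at most $g$ letters by writing each letter as the bit $1$ followed by its $\log\sigma$ bits. A critical pair $(i,j)$ gives a point $(x,y)$ with label $a_i$. Here $x$ and $y$ are the codes of $\rev{s[a_{i-1}..a_i)}$ and $s[b_j..b_{j+1})$, padded with zeros to $G$ bits. The point is inserted in a structure of Lemma~\ref{Grid} associated, through a dictionary, with the identifier of $\mu_{i,j}$.

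Suppose that $[p..q)$ contains a span. The spans it contains are consecutive, say from $i$ to $j$. Write $P=s[p..q)$, $A=s[p..a_i)$, and $C=s[b_j..q)$. Then $|A|,|C|<g$. A point associated with $\mu_{i,j}$ \emph{matches} $P$ if the unpadded codes of $\rev{A}$ and $C$ are prefixes of its $x$ and $y$, respectively.

\begin{lemma}\label{Match}
If the point of a critical pair $(i',j')$ matches $P$, then $P$ occurs at $a_{i'}-|A|$, within $s[0..b_{j'+1})$. Conversely, let $s[p'..q')$ be the leftmost occurrence of $P$, let $q'+g\le n$, and let $[p'..q')$ contain the spans from $i'$ to $j'$. Then either $\mu_{i',j'}$ is the leftmost occurrence of $\mu_{i,j}$, or $(i',j')$ is critical and its point matches $P$.
\end{lemma}
\begin{proof}
The first claim holds because a core determines the substring it covers. For the second, note that the spans in $[p'..q')$ are the shifted spans of $[p..q)$, so $\mu_{i',j'}=\mu_{i,j}$. Suppose that this occurrence of the core is not leftmost. Then span $i'-1$ exists, and span $j'+1$ exists since $b_{j'}+g\le n$. Neither lies in $[p'..q')$, so $a_{i'-1}<p'$ and $b_{j'+1}>q'$. Thus the first component of $S_{i'}$ ends with $A$, and the second component of $S_{j'+1}$ begins with $C$. An earlier occurrence of $S_{i'}\mu_{i',j'}S_{j'+1}$ would give an occurrence of $P$ starting at or before $a_{i'-1}<p'$. Therefore $(i',j')$ is critical, and its point matches $P$.\qed
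\end{proof}

\subsection{Algorithm}

Let $\old(p,q)$ be the test of whether $s[p..q)$ has an earlier occurrence; on success it also returns one. The algorithm extends the current factor by $h$ letters at a time and then finds its end by binary search.

\begin{algorithmic}[1]
\State $p\gets0$
\While{$p<n$}
  \State $e\gets p$
  \Loop
    \State bring the data structures up to date for $e$
    \If{$e+h\ge n$ \textbf{or not} $\old(p,e+h)$} \textbf{break}
    \EndIf
    \State $e\gets e+h$
  \EndLoop
  \State find the largest $q\in[e..\min\{e+h,n\}]$ such that $q=e$ or $\old(p,q)$
  \State $q\gets\max\{q,p+1\}$; report the factor $s[p..q)$; $p\gets q$
\EndWhile
\end{algorithmic}

The value of $e$ never decreases. We read only the words covering $s[0..e{+}h)$, so the delay is at most $h+r$.

\mycap{Data structures.} For the current $e$ we maintain the following.
\begin{enumerate}
\item The suffix tree covers all spans with $b_j\le e+h$. The point of a critical pair $(i,j)$ waits in a queue and is inserted as soon as $b_{j+1}\le e$.
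\item Let $i$ be the first span with $a_i\ge p$. We descend the suffix tree along $N_iS_{i+1}N_{i+1}\cdots$ and record the identifiers of all cores $\mu_{i,j}$ available so far. After the tree grows, the descent resumes from the last vertex passed. So it takes $O(1)$ amortized time per span.
\item A bit mask holds the set of all $d\in[1..\min\{p,2h\}]$ with $s[p{-}d..e{-}d)=s[p..e)$.
\item A table stores an occurrence of every substring of the strings $s[ug..ug{+}4g)$, where $u\ge0$ and $ug+4g\le e$. We list the substrings of such a $4g$-gram only when it is met for the first time, so the total time is $O(n/g+\sigma^{4g}g^2)=O(n/g)$.
\item A \emph{run} is a substring $s[u..v{+}2g)$, where $[u..v]\subseteq[0..n{-}2g]$ is a maximal interval without cuts and has at least $g$ positions. Runs are periodic by Lemma~\ref{Cuts}. A run is \emph{closed} if $v+2g<e$. For every $g$-gram, a table stores a longest closed run beginning with it. This takes $O(1)$ time per cut.
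\end{enumerate}

\mycap{The test.} Let $q\in[e{+}1..e{+}h]$ and $P=s[p..q)$. A table indexed by $s[e{-}2h..q)$, padded on the left if necessary, gives the mask of all $d\le2h$ with $s[e{-}d..q{-}d)=s[e..q)$. Its intersection with the mask of item~3 shows whether $P$ occurs at most $2h$ positions earlier. The same operation updates item~3 when $e$ grows.

Suppose that there is no such nearby occurrence. Then every earlier occurrence of $P$ lies in $s[0..e{-}h)$. There are three cases.

\emph{Case 1: $|P|<3g$.} Since $h\ge4g$, any earlier occurrence lies in one of the $4g$-grams of item~4. Conversely, every occurrence in that table lies in $s[0..e)$ and so is earlier. One lookup answers the test.

\emph{Case 2: $|P|\ge3g$ and $[p..q)$ contains no span.} Then $[p..q{-}2g]$ has no cut. So $P$ is periodic and each of its occurrences lies in a run. We find the smallest period $\pi$ of $P$ from its first $g$ letters in $O(g)$ time.

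Consider a run containing an earlier occurrence of $P$. Its smallest period is also $\pi$. The run is closed: otherwise, shifting the occurrence by multiples of $\pi$, we would get an occurrence $s[p'..q')$ with $e-\pi<q'\le e$, which is nearby. Shifting to the left instead, we see that $P$ occurs in the run at an offset $d<\pi$. So the run begins with $P[\pi{-}d..\pi{-}d{+}g)$ and has length at least $d+|P|$. Conversely, any closed run with these two properties has period $\pi$ and contains $P$ at offset $d$, and this occurrence is earlier. We try all $d\in[0..\pi)$ in the table of item~5, in $O(g)$ time.

\emph{Case 3: $|P|\ge3g$ and $[p..q)$ contains the spans from $i$ to $j$.} We find $j$ by scanning the spans of item~2 with $b_j>e$, and we take the identifier of $\mu_{i,j}$. If the leftmost occurrence of this core begins before span $i$, we check in $O(1)$ time whether the corresponding substring of $s$ is preceded by $A$ and followed by $C$. Then we ask the structure associated with the core for a matching point.

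Any occurrence found by the first check starts before $p$. Any occurrence found by the query lies in $s[0..e)$, by item~1 and Lemma~\ref{Match}, and so is earlier too. Conversely, suppose that the leftmost occurrence of $P$ lies in $s[0..e{-}h)$. By Lemma~\ref{Match}, either the first check finds it or it gives a matching point. This point has already been inserted, because $b_{j'+1}\le e-h+g\le e$. Thus the test is correct.

\mycap{Running time.} A factor $z$ needs $O(|z|/h+\log h)$ tests. There are $O(n/h)$ factors, and hence $O(\lambda n/h)$ tests. Apart from the scans in Case~3, a test takes $O(G\lambda^2)$ expected time by Lemma~\ref{Grid}.

The descent and the scans for $z$ touch only the spans within an interval of length $|z|+h$, and they touch each span $O(\lambda)$ times. This interval does not depend on our random choices. So the descents and scans take $O(\lambda n/g)$ expected time in total. Since $\E|\mu|=O(n/g)$, the same bound covers the suffix tree, the insertions of points, and the tables. The overall expected time is
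$$O\left(\frac{\lambda n}{g}+\frac{\lambda^3Gn}{h}\right)=O\left(\frac{\lambda^2n\log\sigma}{\sqrt{\log n}}\right),$$
which proves Theorem~\ref{ThUpper}.

\begin{thebibliography}{99}

\bibitem{BGKS} Babenko, M., Gawrychowski, P., Kociumaka, T., Starikovskaya, T.: Wavelet trees meet suffix trees. In: SODA (2015)

\bibitem{BS} Bentley, J.L., Saxe, J.B.: Decomposable searching problems I: Static-to-dynamic transformation. J. Algorithms 1(4) (1980)

\bibitem{CLP} Chan, T.M., Larsen, K.G., P\u{a}tra\c{s}cu, M.: Orthogonal range searching on the RAM, revisited. In: SoCG (2011)

\bibitem{CP} Chan, T.M., P\u{a}tra\c{s}cu, M.: Counting inversions, offline orthogonal range counting, and related problems. In: SODA (2010)

\bibitem{CNO} Claude, F., Navarro, G., Ord\'o\~nez, A.: The wavelet matrix: An efficient wavelet tree for large alphabets. Inf. Syst. 47 (2015)

\bibitem{CJS} Clifford, R., Jalsenius, M., Sach, B.: Cell-probe bounds for online edit distance and other pattern matching problems. In: SODA (2015)

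\bibitem{FW} Fine, N.J., Wilf, H.S.: Uniqueness theorems for periodic functions. Proc. Amer. Math. Soc. 16(1) (1965)

\bibitem{FS} Fredman, M.L., Saks, M.E.: The cell probe complexity of dynamic data structures. In: STOC (1989)

\bibitem{Gus} Gusfield, D.: Algorithms on Strings, Trees, and Sequences. Cambridge University Press (1997)

\bibitem{IP} Iacono, J., P\u{a}tra\c{s}cu, M.: Using hashing to solve the dictionary problem (in external memory). In: SODA (2012). arXiv:1104.2799

\bibitem{KK19} Kempa, D., Kociumaka, T.: String synchronizing sets: Sublinear-time BWT construction and optimal LCE data structure. In: STOC (2019)

\bibitem{KK24} Kempa, D., Kociumaka, T.: Lempel-Ziv (LZ77) factorization in sublinear time. In: FOCS (2024). arXiv:2409.12146

\bibitem{KK25} Kempa, D., Kociumaka, T.: On the hardness hierarchy for the $O(n\sqrt{\log n})$ complexity in the word RAM. In: STOC (2025). arXiv:2503.21049

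\bibitem{KopKuc} K\"oppl, D., Kucherov, G.: Near-real-time solutions for online string problems. arXiv:2602.15311 (2026)

\bibitem{Kos} Kosolobov, D.: Faster lightweight Lempel-Ziv parsing. In: MFCS (2015). arXiv:1504.06712

\bibitem{KosLB} Kosolobov, D.: Lempel-Ziv factorization may be harder than computing all runs. In: STACS (2015)

\bibitem{Lar} Larsen, K.G.: The cell probe complexity of dynamic range counting. In: STOC (2012)

\bibitem{LZ} Lempel, A., Ziv, J.: On the complexity of finite sequences. IEEE Trans. Inf. Theory 22(1) (1976)

\bibitem{MNV} Munro, J.I., Nekrich, Y., Vitter, J.S.: Fast construction of wavelet trees. Theor. Comput. Sci. 638 (2016)

\bibitem{OS} Okanohara, D., Sadakane, K.: An online algorithm for finding the longest previous factors. In: ESA (2008)

\bibitem{PTW} Panigrahy, R., Talwar, K., Wieder, U.: Lower bounds on near neighbor search via metric expansion. In: FOCS (2010)

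\bibitem{PT} P\u{a}tra\c{s}cu, M., Thorup, M.: Don't rush into a union: Take time to find your roots. In: STOC (2011)

\bibitem{Star} Starikovskaya, T.: Computing Lempel-Ziv factorization online. In: MFCS (2012). arXiv:1202.5233

\bibitem{Ukk} Ukkonen, E.: On-line construction of suffix trees. Algorithmica 14(3) (1995)

\bibitem{VZ} Verbin, E., Zhang, Q.: The limits of buffering: A tight lower bound for dynamic membership in the external memory model. In: STOC (2010)

\bibitem{Wil} Willard, D.E.: Log-logarithmic worst-case range queries are possible in space $\Theta(N)$. Inf. Process. Lett. 17(2) (1983)

\bibitem{Yam} Yamamoto, J., I, T., Bannai, H., Inenaga, S., Takeda, M.: Faster compact on-line Lempel-Ziv factorization. In: STACS (2014). arXiv:1305.6095

\end{thebibliography}

\end{document}
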